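# Global existence beyond contact for a Navier–Stokes fluid interacting with a linearly elastic shell

Claude

*Autonomous unpublished manuscript*

## Conventions and notation

We write $\|\cdot\|_p$ for the $L^p$ norm, $(\cdot,\cdot)$ for the $L^2$ product, $\mathcal H^2$ for two-dimensional Hausdorff measure, and $\Phi_\#\mu$ for an image measure. Functions defined on subsets are extended by zero. If $u$ is defined on the fluid domain, $\nabla u$ is its gradient in that domain, extended by zero. The distributional derivative of a $BV$ function $F$ is $DF$. Facts (F1)–(F3) are stated in Appendix A.1.

## 1 Introduction

The large-data theory of viscous fluids bounded by thin elastic walls goes back to Chambolle, Desjardins, Esteban and Grandmont [CDEG], who constructed weak solutions for a damped plate. Grandmont [G] removed the damping. Lengeler [L, Theorem 5.3], see also [LR], treated a linear Koiter shell of arbitrary shape that moves along its reference normals. His solutions exist until the displacement reaches the width $\kappa$ of a tubular neighbourhood of the reference surface. Later results cover nonlinear shells [MS] and Navier slip [MR], but they too end, at the latest, at the first self-contact. For rigid bodies, solutions beyond collisions were obtained in [SST, F]. For a beam above a two-dimensional fluid, Grandmont and Hillairet [GH] excluded contact in the damped case. Casanova, Grandmont and Hillairet [CGH] then constructed global weak solutions without damping, allowing contact, and Liu [Liu] recently excluded contact for strong solutions of the undamped problem. In three dimensions, contact has been excluded under extra regularity assumptions [BKLM1], or when the energy is small relative to the squared mean height [BKLM2]. Solutions with contact are known for compressible fluids [KMT, T]. We know of no such result for a plate or shell bounding a three-dimensional incompressible fluid.

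Here we prove that the system of [L] has a weak solution **for all times and all finite-energy data** (Theorem 5.2). The shell may leave the tubular neighbourhood, reach focal points, touch the rigid wall or itself, and cut the fluid into pieces. As in [CGH], which is the closest earlier result, test fields vanish near the points of degeneracy, and no contact law is prescribed there.

If the movable part of the shell lies on the boundary of the convex hull of the reference domain, no further restriction is needed. This covers every convex domain and every flat plate closing a container from above. For such plates we also prove that the contact set has zero area at every time. In arbitrary geometry one restriction remains. We do not obtain the momentum balance in a drop which is cut off from the rigid wall and, at the same time, borders a self-contact set of positive area.

The main difficulty is compactness of the velocities. The argument of [CGH] uses stream functions and Lipschitz graphs, and that of [L] uses a uniform extension operator. These tools are unavailable here. Instead we show that a loss of compactness would produce a harmonic gradient satisfying a Robin condition. A Gauss–Green formula in $BV$ excludes this, without any regularity of the contact set. Our approximation uses minimization with a discrete flow map, an idea of Benešová, Kampschulte and Schwarzacher [BKS]. The extension along normals, the correction of mean values and the use of equicontinuous moments come from [L].

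Section 2 develops the tools for degenerate domains. Sections 3 and 4 describe the model. Section 5 contains the main theorem and the construction, and Section 6 treats convex shells and plates. Section 7 lists open questions.

## 2 Variable domains

Let $\Omega\subset\mathbb R^3$ be a bounded $C^4$ domain. Its boundary $\Sigma$ has outer normal $\nu$, area measure $dA$ and principal curvatures $h_1,h_2$, the eigenvalues of $-d\nu$. The rigid part $\Gamma\subset\Sigma$ is open, has $C^{1,1}$ boundary and meets every component of $\Sigma$. The movable part is $M=\Sigma\setminus\Gamma$, with interior $M^\circ$. On $\Sigma\times\mathbb R$ put
$$\Lambda(q,s)=q+s\nu(q),\qquad \gamma(q,s)=(1-sh_1(q))(1-sh_2(q)).$$
Then $\Lambda\in C^3$, and its Jacobian is $\gamma\in C^2$. Let $\kappa$ be maximal such that $\Lambda$ is a diffeomorphism on $\Sigma\times(-\kappa,\kappa)$.

For $\eta\in H^2(\Sigma)$ let
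$$\Phi_\eta=\Lambda(\cdot,\eta),\qquad \Sigma_\eta=\Phi_\eta(\Sigma),\qquad N_\eta=d\Phi_\eta e_1\times d\Phi_\eta e_2,$$
where $e_1,e_2$ is an oriented orthonormal frame. We have $N_\eta\cdot\nu=\gamma(\eta):=\gamma(\cdot,\eta)$. Every norm $\|N_\eta\|_p$, $p<\infty$, is controlled by $\|\eta\|_{H^2}$. By (F1), $\Sigma_\eta$ is countably rectifiable and $\mathcal H^2(\Sigma_\eta)<\infty$.

For $x\notin\Sigma_\eta$ let $\chi_\eta(x)$ be the winding number of $\Phi_\eta$ about $x$. By homotopy invariance,
$$\chi_{\tilde\eta}(x)=\chi_\eta(x)\quad\text{if }\operatorname{dist}(x,\Sigma_\eta)>\|\tilde\eta-\eta\|_\infty. \tag{2.1}$$
Counting signed crossings during the homotopy from $0$ to $\eta$ gives, for almost every $x$,
$$\chi_\eta(x)=1_\Omega(x)+\sum_{\Lambda(q,s)=x}\operatorname{sgn}\gamma(q,s)\,\big(1_{0<s<\eta(q)}-1_{\eta(q)<s<0}\big). \tag{2.2}$$
The change of variables formula and Stokes' theorem between the graphs of $0$ and $\eta$ yield
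$$\int\chi_\eta\,dx=|\Omega|+\int_\Sigma\int_0^\eta\gamma\,ds\,dA,\qquad 
\int\chi_\eta\operatorname{div}F\,dx=\int_\Sigma F(\Phi_\eta)\cdot N_\eta\,dA. \tag{2.3}$$
By approximation this holds for all $\eta\in H^2$ and all locally Lipschitz $F$.

**Definition 2.1.** A displacement $\eta\in H^2_0(M)$ is *admissible* if $\eta h_1\le1$, $\eta h_2\le1$ and $\chi_\eta\in\{0,1\}$. Its fluid domain is the bounded open set $\Omega_\eta=\{\chi_\eta=1\}$. A *contact point* is a point of $\Sigma_\eta$ with more than one preimage. A point $q\in\Sigma$ is *singular* if $\gamma(q,\eta(q))=0$ or $\Phi_\eta(q)$ is a contact point. Otherwise it is *regular*. The singular set is denoted by $S(\eta)$.

If $\|\eta\|_\infty<\kappa$, then $\eta$ is admissible, $S(\eta)=\emptyset$, and $\Omega_\eta$ is the domain used in [L]. By (2.1), a uniform limit of admissible displacements is admissible if it belongs to $H_0^2(M)$.

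**Lemma 2.2.** *Let $q_0$ be regular for an admissible $\eta$, and put $s_0=\eta(q_0)$. There are an interval $J=(s_0-3r,s_0+3r)$ and an arbitrarily small coordinate square $V\ni q_0$ such that $\Lambda$ is a diffeomorphism with $\gamma>0$ near $\overline V\times\overline J$. Moreover, with $B=\Lambda(V\times J)$, every $\tilde\eta\in H^2(\Sigma)$ uniformly close to $\eta$ satisfies*
$$|\tilde\eta-s_0|<r\ \text{ on }V,\qquad \Phi_{\tilde\eta}^{-1}(B)=V,\qquad B\cap\{\chi_{\tilde\eta}=1\}=\Lambda\big((V\times J)\cap\{s<\tilde\eta\}\big),$$
*and $\chi_{\tilde\eta}=0$ in the part of $B$ above the graph.*

*Proof.* Choose an open set $V'\times J'\ni(q_0,s_0)$ on which $\Lambda$ is an orientation-preserving diffeomorphism, with $\eta(\overline{V'})\subset J'$. The compact set $\Phi_\eta(\Sigma\setminus V')$ misses $\Phi_\eta(q_0)$. Choose $V\times J\Subset V'\times J'$ so that $\overline B$ misses this set and $|\eta-s_0|<r/2$ on $V$. This gives the first two properties.

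The graph divides $B$ into two connected parts. By (2.3), the winding number below the graph exceeds the one above it by one. For $\eta$ these numbers are therefore $1$ and $0$. By (2.1) the same holds for $\tilde\eta$. ∎

We call $B$ a *box* with base $V$. For each box we fix $\zeta\in C_c^\infty(J)$ with $\zeta=1$ for $|s-s_0|\le2r$. The lemma shows that the regular set is open, also in space-time if $\eta$ depends continuously on time. It also shows that all uniformly nearby elements of $H_0^2(M)$ are admissible if $S(\eta)=\emptyset$.

The lower part of a box lies in one component $G$ of $\Omega_\eta$. We say that the points of its base *border* $G$.

**Definition 2.3.** A component $G$ of $\Omega_\eta$ is *exceptional* if both of the following hold:

1. No regular point of $\Gamma$ borders $G$.
2. The contact points at which $G$ does not have Lebesgue density zero form a set of positive $\mathcal H^2$ measure.

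For $u\in H^1(\Omega_\eta)$ and almost every regular $q$, let $\operatorname{tr}u(q)$ be the limit of $u(\Lambda(q,s))$ as $s\uparrow\eta(q)$. In a box, integration along normals gives
$$\Big\|\operatorname{tr}u-\frac1\delta\int_{\eta-\delta}^{\eta}u\circ\Lambda\,ds\Big\|_{L^2(V)}\le C\delta^{1/2}\|\nabla u\|_2\qquad(0<\delta<r). \tag{2.4}$$
For fixed $\delta$, the average in (2.4) is an operator $L^2(\mathbb R^3)\to L^2(V)$ which depends continuously, in norm, on $\eta\in C(\Sigma)$. Suppose that the displacements converge uniformly and the gradients are bounded in $L^2$. Then weak or strong $L^2$ convergence of the velocities implies the same kind of convergence of the traces in $L^2(V)$. This remains true after integration in time.

**Definition 2.4.** The space $\mathcal V(\eta)$ consists of the pairs $(v,u)\in L^2(M)\times H^1(\Omega_\eta)^3$ such that $u\in BV(\mathbb R^3)$, $\operatorname{tr}u=v\nu$ almost everywhere on the regular set, and
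$$\int_{\Omega_\eta}u\cdot\nabla\psi\,dx=\int_Mv\,\gamma(\eta)\,\psi(\Phi_\eta)\,dA\qquad\text{for all }\psi\in C^1(\mathbb R^3). \tag{2.5}$$
The space $\mathcal L(\eta)$ consists of the pairs $v\in H_0^2(M)\cap W^{1,\infty}(\Sigma)$, $u\in W^{1,\infty}(\mathbb R^3)^3$ with $\operatorname{div}u=0$ in $\Omega_\eta$ and $u\circ\Phi_\eta=v\nu$ on $\Sigma$.

**Lemma 2.5.** *Let $\eta$ be admissible and $(v,u)\in\mathcal L(\eta)$.*

*(a) If $0\le\sigma\|\nabla u\|_\infty<1$, then $\Psi_\sigma=\mathrm{id}+\sigma u$ is bi-Lipschitz, $\Phi_{\eta+\sigma v}=\Psi_\sigma\circ\Phi_\eta$, and $\chi_{\eta+\sigma v}\circ\Psi_\sigma=\chi_\eta$.*

*(b) We have $\int_{\Omega_\eta}\nabla u^T:\nabla u\,dx=-\int_M\partial_s\gamma(\eta)\,v^2\,dA$.*

*(c) We have $(v,\chi_\eta u)\in\mathcal V(\eta)$ and*
$$\|\chi_\eta u\|_{BV}+\|\chi_\eta u\|_{5/2}\le C\big(\|u\|_{H^1(\Omega_\eta)}+\|v\|_2\big),$$
*where $C$ depends only on $\Omega$ and a bound for $\|\eta\|_{H^2}$.*

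*Proof.* (a) Only the last identity needs comment. For $x\notin\Sigma_\eta$, the maps $\Psi_{\sigma'}\circ\Phi_\eta-\Psi_{\sigma'}(x)$, $0\le\sigma'\le\sigma$, form a homotopy that avoids the origin.

(b) By (a) and (2.3), for small $\sigma>0$,
$$\int_{\Omega_\eta}\det(I+\sigma\nabla u)\,dx=|\Omega_\eta|+\int_M\int_\eta^{\eta+\sigma v}\gamma\,ds\,dA.$$
Compare the coefficients of $\sigma^2$.

(c) Equation (2.5) is (2.3) with $F=\psi u$. For scalar Lipschitz $F$, (2.3) gives
$$D(\chi_\eta F)=\chi_\eta\nabla F\,dx-\Phi_{\eta\#}\big(F(\Phi_\eta)N_\eta\,dA\big).$$
Taking $F=u_i$ proves the $BV$ bound. Taking $F=|u|^{5/3}$ and using $BV(\mathbb R^3)\subset L^{3/2}$ gives
$$\|\chi_\eta u\|_{5/2}^{5/3}\le C\int_{\Omega_\eta}|u|^{2/3}|\nabla u|\,dx+C\|v\|_2^{5/3}\|N_\eta\|_6 .$$
Hölder's inequality finishes the proof. ∎

**Corollary 2.6.** *Let $\eta_n$ be admissible, bounded in $H^2$ and uniformly convergent to $\eta$. Let $(v_n,u_n)\in\mathcal L(\eta_n)$ satisfy $\|v_n\|_2+\|u_n\|_{H^1(\Omega_{\eta_n})}\le C$. Then, for a subsequence and some $(v,u)\in\mathcal V(\eta)$, we have $\chi_{\eta_n}u_n\to u$ in $L^2$ and $v_n\rightharpoonup v$ in $L^2$. The latter convergence is strong on compact subsets of the regular set.*

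*Proof.* Lemma 2.5(c) gives compactness in $L^2$ and $u\in BV$. By (2.1), $u$ vanishes outside $\Omega_\eta$ and lies in $H^1(\Omega_\eta)$. Equation (2.5) passes to the limit, and (2.4) gives the assertions on traces. ∎

**Test fields.** Let $\mathcal T(\eta)$ be the space of all $\varphi\in C_c^2(\mathbb R^3)^3$ such that

- (T1) $\operatorname{div}\varphi=0$ near $\Omega_\eta\cup\Sigma_\eta$;
- (T2) $\varphi=0$ near $\Phi_\eta(S(\eta)\cup\overline\Gamma)$;
- (T3) $\varphi(\Lambda(q,s))$ is parallel to $\nu(q)$ for $(q,s)$ near the graph of $\eta$.

In a box, the field $\alpha(q,s)\nu(q)$ has divergence $\gamma^{-1}\partial_s(\gamma\alpha)$. Hence, near the graph,
$$\varphi(\Lambda(q,s))=\frac{c(q)}{\gamma(q,s)}\,\nu(q),\qquad c\in C_c^2(M^\circ\setminus S(\eta)). \tag{2.6}$$
We call $c$ the *flux* of $\varphi$. Quotients by $\gamma$ are set to zero off its support. By (2.1) and (2.6), $(c/\gamma(\tilde\eta),\varphi)\in\mathcal L(\tilde\eta)$ for every admissible Lipschitz $\tilde\eta$ uniformly close to $\eta$.

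We also need a local extension operator. Take a box and write $dA=m(y)\,dy$ on its base. Let $e$ be supported in a fixed compact subset of the base, with $\int e\,dA=0$. With $\mathcal B$ from (F3), the field $(-\zeta'(s)\mathcal B(me),\,\zeta(s)me)$ is solenoidal in $(y,s)$ and compactly supported. Let $\mathcal Fe$ be its Piola transform under $\Lambda$. Then
$$\operatorname{div}\mathcal Fe=0\ \text{ in }\mathbb R^3,\qquad \operatorname{supp}\mathcal Fe\subset B,\qquad (\mathcal Fe)\circ\Lambda=e\nu/\gamma\ \text{ for }|s-s_0|<2r. \tag{2.7}$$
The operator $\mathcal F$ is linear, and bounded in $L^p$ and in $W^{1,p}$ for $1\le p\le\infty$.

The next proposition is the key to compactness.

**Proposition 2.7.** *Let $\eta$ be admissible, and let $(\beta,w)\in\mathcal V(\eta)$ satisfy*
$$(w,\varphi)+(\beta,c/\gamma(\eta))=0\quad\text{for every }\varphi\in\mathcal T(\eta)\text{ with flux }c. \tag{2.8}$$
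*Then $w=0$ on every component $G$ of $\Omega_\eta$ that is not exceptional.*

*Proof.* Solenoidal fields in $C_c^\infty(G)$ belong to $\mathcal T(\eta)$. By de Rham's theorem, $w=\nabla\pi$ in $G$. By (2.5), $\pi$ is harmonic.

Suppose first that a regular point of $\Gamma$ borders $G$. In a box around it with base in $\Gamma$, the trace of $w$ vanishes. Its zero extension is therefore in $H^1(B)$ and is free of divergence and curl. It is harmonic and vanishes above the graph. Analyticity gives $w=0$ in $B$ and then in $G$.

We may thus assume that $G$ has density zero at $\mathcal H^2$-almost every contact point.

*Step 1: a Robin condition.* Let $R$ be the open set of regular points of $M^\circ$ bordering $G$. Since $\pi$ is smooth in $G$ and $\nabla\pi\in L^2(G)$, it has a trace in $L^2_{\rm loc}(R)$.

Let $c\in C_c^2(R)$ have mean zero. Write $c=\sum c_j$ with $c_j$ supported in the base of a box, and put $\varphi_0=\sum\zeta_jc_j\nu/\gamma$. The function $1_G\operatorname{div}\varphi_0$ belongs to $C_c^2(G)$ and has integral $\int c\,dA=0$. Using (F3) in $G$, we obtain
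$$\varphi=\varphi_0-\mathcal B(1_G\operatorname{div}\varphi_0)\in\mathcal T(\eta). \tag{2.9}$$
This field has flux $c$ and vanishes on the other components of $\Omega_\eta$. Integrate by parts, along normals for $\varphi_0$ and in $G$ for the second term. The volume terms cancel, leaving $(w,\varphi)=\int_Rc\operatorname{tr}\pi\,dA$.

By (2.8), $\operatorname{tr}\pi+\beta/\gamma(\eta)$ is therefore one constant on all of $R$. Subtracting it from $\pi$, we have
$$\beta=-\gamma(\eta)\operatorname{tr}\pi\quad\text{on }R. \tag{2.10}$$

*Step 2: traces.* Put $P=1_G\arctan\pi$. By (F2), $P\in BV(\mathbb R^3)$. At almost every contact point, both traces $P^\pm$ vanish by our density assumption.

Let $\Sigma^1$ be the set of the remaining points of $\Sigma_\eta$, oriented by $\mathbf n=N_\eta/|N_\eta|$. By (2.3) and (F1), the restriction of $D\chi_\eta$ to $\Sigma^1$ is $-\mathbf n\,\mathcal H^2$. Thus $\chi_\eta^+=0$, and hence $P^+=0$ and $w^+=0$, almost everywhere on $\Sigma^1$. Since $w\in BV$, the trace $w^-$ is integrable there. Equation (2.5) identifies the measure $\operatorname{div}w$, so
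$$w^-\cdot\mathbf n\,\mathcal H^2=\Phi_{\eta\#}(\beta\gamma(\eta)\,dA)\quad\text{on }\Sigma^1. \tag{2.11}$$

In a box, the part of $\nu\cdot DP$ carried by $\Sigma_\eta$ equals $-\Phi_{\eta\#}(\operatorname{tr}P\,\gamma(\eta)\,dA)$ by Fubini's theorem. By (F2) it also equals $-P^-\Phi_{\eta\#}(\gamma(\eta)\,dA)$. Hence $P^-\circ\Phi_\eta=\operatorname{tr}P$ almost everywhere on the regular set.

*Step 3: Gauss–Green.* Let $w_L=w/\max(1,|w|/L)$. By (F2), $Pw_L$ is a compactly supported $BV$ field. Its divergence has total mass zero, which means
$$\int_G\big(\nabla P\cdot w_L+P\operatorname{div}w_L\big)\,dx=\int_{\Sigma^1}P^-\,(w^-)_L\cdot\mathbf n\,d\mathcal H^2 .$$
In $G$ we have $|\operatorname{div}w_L|\le C|\nabla w|1_{|w|>L}$. Let $L\to\infty$ by dominated convergence and apply (2.11). At singular points mapped into $\Sigma^1$ we have $\gamma(\eta)=0$, so only $R$ contributes. With (2.10),
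$$\int_G\frac{|w|^2}{1+\pi^2}\,dx=-\int_R\gamma(\eta)^2\,\operatorname{tr}\pi\;\arctan(\operatorname{tr}\pi)\,dA\le0 .$$
Thus $w=0$ in $G$. ∎

## 3 Koiter energy

We use the energy of [L, Chapter 3]. Let $\mathrm{II}$ and $\mathrm{III}$ be the second and third fundamental forms of $M$, let $\mathbb C$ be the positive definite elasticity tensor, and let $2\epsilon_0$ be the thickness. Then
$$K(\eta)=\frac12\int_M\epsilon_0\,\mathbb C(\eta\,\mathrm{II},\eta\,\mathrm{II})+\frac{\epsilon_0^3}{3}\,\mathbb C(\nabla^2\eta-\eta\,\mathrm{III},\nabla^2\eta-\eta\,\mathrm{III})\,dA .$$
We use only that $K(\eta)=K(\eta,\eta)$ for a continuous, symmetric, nonnegative bilinear form on $H_0^2(M)$, and that
$$\|\eta\|_{H^2}^2\le C\big(K(\eta)+\|\eta\|_2^2\big). \tag{3.1}$$

## 4 Statement of the problem

With densities and viscosity equal to one, the equations are
$$\begin{aligned}
\partial_tu+(u\cdot\nabla)u&=\operatorname{div}\mathbb T+f,\qquad \operatorname{div}u=0&&\text{in }\Omega_{\eta(t)},\\
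u\circ\Phi_\eta&=\partial_t\eta\,\nu&&\text{on }\Sigma,\\
\partial_t^2\eta+\operatorname{grad}_{L^2}K(\eta)&=g-(\mathbb T\circ\Phi_\eta)N_\eta\cdot\nu&&\text{on }M.
\end{aligned}$$
The shell is clamped along $\partial M$, and $(\eta,\partial_t\eta,u)=(\eta_0,v_0,u_0)$ at $t=0$. We take
$$\mathbb T=\nabla u+\theta\nabla u^T-pI,\qquad a_\eta(u,\varphi)=\int_{\Omega_\eta}(\nabla u+\theta\nabla u^T):\nabla\varphi\,dx,\qquad\theta\in\{0,1\}.$$
The value $\theta=1$ gives the Cauchy stress, while $\theta=0$ gives the weak formulation of [L]. The two are identified in [L, Section A.5], but Lemma 2.5(b) shows that they differ by a boundary term when $M$ is curved. We treat both.

The energy is $\mathcal E=\frac12\|u\|_2^2+\frac12\|\partial_t\eta\|_2^2+K(\eta)$. Its value on the initial data is $\mathcal E_0$. The energy inequality reads
$$\mathcal E(t)+\int_0^ta_\eta(u,u)\,dt'\le\mathcal E_0+\int_0^t(f,u)+(g,\partial_t\eta)\,dt'. \tag{4.1}$$

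## 5 Existence

We call the data *admissible* if

- $f\in L^2_{\rm loc}([0,\infty);L^2(\mathbb R^3))$ and $g\in L^2_{\rm loc}([0,\infty);L^2(M))$;
- $\eta_0$ is admissible and $S(\eta_0)=\emptyset$;
- $v_0\in L^2(M)$ and $u_0\in L^2(\Omega_{\eta_0})$ satisfy (2.5).

This includes the data of [L], where only the values of $f$ on a bounded set matter.

For a continuous family of admissible displacements, a *test field* is a field $\varphi\in C_c^2([0,\infty)\times\mathbb R^3)^3$ satisfying (T1)–(T3), with neighbourhoods taken in space-time. Its flux $c$ is $C^2$ and compactly supported in $\{(t,q):q\in M^\circ\setminus S(\eta(t))\}$. We put $b=c/\gamma(\eta)$, so that $\varphi\circ\Phi_\eta=b\nu$. A test field is *allowed* if, for almost every $t$, it vanishes on all exceptional components of $\Omega_{\eta(t)}$.

**Definition 5.1.** A pair $(\eta,u)$ is a *global weak solution* if the following hold.

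1. On bounded time intervals, $\eta\in L^\infty(H_0^2)\cap W^{1,\infty}(L^2)$, $u\in L^\infty(L^2)$ and $\nabla u\in L^2(L^2)$.
2. Every $\eta(t)$ is admissible, $\eta(0)=\eta_0$, and $(\partial_t\eta,u)(t)\in\mathcal V(\eta(t))$ for almost every $t$.
3. For every allowed test field,
$$\begin{aligned}\int_0^\infty\Big[-(u,\partial_t\varphi)-(u\otimes u,\nabla\varphi)+a_\eta(u,\varphi)-(\partial_t\eta,\partial_tb)+2K(\eta,b)\Big]dt\\=\int_0^\infty\big[(f,\varphi)_{\Omega_\eta}+(g,b)\big]dt+(u_0,\varphi(0))+(v_0,b(0)).\end{aligned} \tag{5.1}$$

**Theorem 5.2.** *For all admissible data there is a global weak solution satisfying (4.1) for almost every $t>0$. Moreover:*

*(i) If $M$ lies on the boundary of the convex hull of $\Omega$, there are no exceptional components. Hence (5.1) holds for every test field.*

*(ii) If $\Omega\subset\{x_3<0\}$ and $M\subset\{x_3=0\}$, then, in addition, $S(\eta(t))\cap M$ has zero area for every $t\ge0$.*

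*(iii) If $\theta=0$ and $|\eta|<\kappa$ on $[0,T]\times M$, then $(\eta,u)$ is a weak solution on $(0,T)$ in the sense of [L, Definition 5.1].*

Parts (i) and (ii) are proved in Section 6, and part (iii) in Appendix A.2. We begin the existence proof with compactness. In the next proposition, $u_n$ and $\nabla u_n$ are restricted to the fluid domain and then extended by zero.

**Proposition 5.3.** *Let $(\bar\eta_n,v_n,u_n)$ be step functions on $[0,T]$, with $\bar\eta_n(t)$ admissible and $(v_n,u_n)(t)\in\mathcal L(\bar\eta_n(t))$. Assume that $\bar\eta_n$ converges uniformly to a continuous $\eta$, that $(v_n,u_n)\rightharpoonup(v,u)$ in $L^2$, and that*
$$\sup_t\big(\|\bar\eta_n\|_{H^2}+\|v_n\|_2+\|u_n\|_2\big)+\int_0^T\|\nabla u_n\|_2^2\,dt\le C. \tag{5.2}$$
*Then $\nabla u_n\rightharpoonup\nabla u$, and $(v,u)(t)\in\mathcal V(\eta(t))$ for almost every $t$.*

*Assume further that, for each $t_*\in(0,T)$ and each $\psi\in\mathcal T(\eta(t_*))$ with flux $c_\psi$, the moments $m_n(t)=(u_n(t),\psi)+(v_n(t),c_\psi/\gamma(\eta(t)))$ satisfy*
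$$\lim_{\delta\to0}\ \limsup_{n\to\infty}\ \sup_{|t-t_*|<\delta}|m_n(t)-m_n(t_*)|=0. \tag{5.3}$$
*Then, for every allowed test field $\varphi$ with flux $c$,*
$$|\nabla\varphi|\,(u_n-u)\to0\quad\text{and}\quad c\,(v_n-v)\to0\qquad\text{in }L^2(0,T;L^2). \tag{5.4}$$

*Proof.* The weak limit of the gradients is identified by (2.1). Equation (2.5) passes to weak limits. The trace condition follows from (2.4), after covering the regular set in space-time by countably many products of intervals and bases. Finally, $\int_0^T\|u\|_{BV}^2\,dt<\infty$ by Lemma 2.5(c) and lower semicontinuity. This proves the first part.

Let $t_*$ be a Lebesgue point of the $L^2$-valued function $(v,u)$, with $(v,u)(t_*)\in\mathcal V(\eta(t_*))$, at which $\varphi$ vanishes on the exceptional components. Almost every time has these properties. For any $\psi\in\mathcal T(\eta(t_*))$, the averages of $m_n$ over short intervals converge to those of the corresponding moment $m$ of $(v,u)$. Therefore (5.3) implies $m_n(t_*)\to m(t_*)$.

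Put $\rho_n(t)=\||\nabla\varphi|(u_n-u)\|_2+\|c(v_n-v)\|_2$ and fix $\sigma>0$. We claim that
$$\big(\rho_n(t_*)-\sigma\|\nabla u_n(t_*)\|_2\big)_+\to0. \tag{5.5}$$
Otherwise, along a subsequence, $\rho_n(t_*)$ stays away from zero and $\|\nabla u_n(t_*)\|_2$ is bounded. Corollary 2.6 provides a limit $(v',u')\in\mathcal V(\eta(t_*))$. Since the moments converge, its difference from $(v,u)(t_*)$ satisfies (2.8). By Proposition 2.7, $u'=u(t_*)$ on every component that is not exceptional. Taking traces, $v'=v(t_*)$ at almost all points bordering such components, and these points include $\{c(t_*)\ne0\}$. The strong convergences in Corollary 2.6 now give $\rho_n(t_*)\to0$ along a further subsequence, a contradiction.

The functions $\rho_n$ are uniformly bounded. By (5.5) and dominated convergence, $\limsup_n\|\rho_n\|_{L^2(0,T)}\le C\sigma$. Let $\sigma\to0$. ∎

**The discrete problem.** Choose Lipschitz $\eta_{0,n}\to\eta_0$ in $H_0^2(M)$. By Lemma 2.2 we may assume that they are admissible. Choose $\varepsilon=\varepsilon_n\to0$ with $\|\eta_{0,n}\|_{W^{1,\infty}}\le1/\varepsilon$, and put
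$$\tau=\varepsilon^5,\qquad t_k=k\tau,\qquad [v,u]=\varepsilon\|v\|_{W^{1,\infty}(\Sigma)}+\varepsilon^2\|u\|_{W^{1,\infty}(\mathbb R^3)}.$$
We suppress $n$ and write $\Omega^k=\Omega_{\eta^k}$. Let $f^k,g^k$ be the means of $f,g$ over $(t_k,t_{k+1})$, and let $\ell^k(v,u)=(f^k,u)_{\Omega^k}+(g^k,v)$.

Start with $\eta^0=\eta_{0,n}$, $v^0=v_0$, $Y^0=\mathrm{id}$ and $U^0=u_0|_{\Omega^0}$. Let $(v^{k+1},u^{k+1})$ minimize
$$\tfrac12\|u\circ Y^k-U^k\|_{L^2(\Omega^0)}^2+\tfrac12\|v-v^k\|_2^2+K(\eta^k+\tau v)+\tfrac\tau2a_{\eta^k}(u,u)+\tfrac\tau2[v,u]^2-\tau\ell^k(v,u)$$
over all $(v,u)\in\mathcal L(\eta^k)$ with $(\eta^k+\tau v)h_i\le1$ for $i=1,2$. Then set
$$\eta^{k+1}=\eta^k+\tau v^{k+1},\qquad U^{k+1}=u^{k+1}\circ Y^k,\qquad Y^{k+1}=Y^k+\tau U^{k+1}.$$
Norms and products involving $U^k$ are taken over $\Omega^0$. Put $\mathcal E^k=\frac12\|U^k\|_2^2+\frac12\|v^k\|_2^2+K(\eta^k)$.

**Proposition 5.4.** *Fix $T>0$. For large $n$ the scheme can be continued beyond time $T$. Every $\eta^k$ is admissible, and $Y^k$ is a bi-Lipschitz map of $\mathbb R^3$ taking $\Omega^0$ onto $\Omega^k$. With $C$ depending only on $T$ and the data,*
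$$\mathcal E^{k+1}+\tau a_{\eta^k}(u^{k+1},u^{k+1})+\tau[v^{k+1},u^{k+1}]^2\le\mathcal E^k+\tau\ell^k(v^{k+1},u^{k+1}), \tag{5.6}$$
$$\max_k\big(\mathcal E^k+\|\eta^k\|_{H^2}\big)+\sum_k\tau\big(\|\nabla u^{k+1}\|_{L^2(\Omega^k)}^2+[v^{k+1},u^{k+1}]^2\big)\le C, \tag{5.7}$$
$$\|\eta^k\|_{W^{1,\infty}}\le C/\varepsilon,\qquad \tau\|u^{k+1}\|_{W^{1,\infty}}\le C\varepsilon^{1/2},\qquad |\det\nabla Y^k-1|\le C\varepsilon\ \text{ in }\Omega^0. \tag{5.8}$$
*If $(b,\varphi)\in\mathcal L(\eta^k)$ and $\gamma(\eta^{k+1})>0$ on $\operatorname{supp}b$, then*
$$\mathcal R^k(b,\varphi):=(U^{k+1}-U^k,\varphi\circ Y^k)+(v^{k+1}-v^k,b)+\tau\big(2K(\eta^{k+1},b)+a_{\eta^k}(u^{k+1},\varphi)-\ell^k(b,\varphi)\big)$$
*satisfies*
$$|\mathcal R^k(b,\varphi)|\le\tau\,[v^{k+1},u^{k+1}]\,[b,\varphi]. \tag{5.9}$$

*Proof.* Assume inductively that the geometric assertions hold up to index $k$, where $t_k\le T$, and that all Jacobians so far lie in $[\frac12,2]$ on $\Omega^0$.

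The constraint set is convex and contains zero. By (3.1), a minimizing sequence is bounded in $(H^2\cap W^{1,\infty})\times W^{1,\infty}$. A subsequence converges weakly-* and locally uniformly. This preserves the constraints, and the functional is lower semicontinuous. So a minimizer exists.

Compare it with its multiple by $1-\sigma$ and let $\sigma\downarrow0$. Using $2Q(x,x-y)\ge Q(x)-Q(y)$ for nonnegative quadratic forms $Q$, we obtain (5.6).

With $F^k=\|f^k\|_2+\|g^k\|_2$, the last term of (5.6) is at most $2\tau F^k\sqrt{\mathcal E^{k+1}}$. Hence $\sqrt{\mathcal E^{k+1}}\le\sqrt{\mathcal E^k}+2\tau F^k$. Summation, (3.1) and Lemma 2.5(b) give (5.7) up to the new index, with a constant independent of $k$ and $n$. The first bound in (5.8) follows, and so does
$$\sum_{j\le k}\big(\tau\|u^{j+1}\|_{W^{1,\infty}}\big)^2\le C\tau\varepsilon^{-4}=C\varepsilon.$$
For small $\varepsilon$, Lemma 2.5(a) shows that $\eta^{k+1}$ is admissible and $Y^{k+1}(\Omega^0)=\Omega^{k+1}$. Since $u^{j+1}$ is solenoidal in $\Omega^j$, there we have
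$$\det(I+\tau\nabla u^{j+1})=1+O(\tau^2\|\nabla u^{j+1}\|_\infty^2).$$
Multiplying these factors proves (5.8) and closes the induction.

Under the last hypothesis of the proposition, the inequality constraints are strict on $\operatorname{supp}b$. We may therefore vary the minimizer by $\pm\sigma(b,\varphi)$. The triangle inequality for $[\cdot,\cdot]$ gives (5.9). ∎

*Proof of the existence assertion in Theorem 5.2.*

*Step 1: the limit.* Let $\eta_n$ be the piecewise affine interpolant of the $\eta^k$. On $[t_k,t_{k+1})$ put
$$\bar\eta_n=\eta^k,\qquad v_n=v^{k+1}=\partial_t\eta_n,\qquad u_n=u^{k+1}|_{\Omega^k}.$$
These functions satisfy (5.2). By the Arzelà–Ascoli theorem and a diagonal argument, a subsequence satisfies, for every $T$,
$$\eta_n\to\eta\ \text{ in }C([0,T];W^{1,5}(\Sigma)),\qquad (\eta_n,v_n,u_n)\overset{*}{\rightharpoonup}(\eta,v,u)\ \text{ in }L^\infty(0,T;H_0^2\times L^2\times L^2),$$
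where $v=\partial_t\eta$. The step functions with values $\eta^k$ or $\eta^{k+1}$ have the same uniform and weak limits as $\eta_n$.

The first part of Proposition 5.3 gives items 1 and 2 of Definition 5.1. To obtain (4.1), sum (5.6), integrate against a nonnegative function of time, and use (5.8) and weak lower semicontinuity.

*Step 2: equicontinuity.* Let $\psi\in\mathcal T(\eta(t_*))$. For $t_k$ near $t_*$ and large $n$, put $b^k=c_\psi/\gamma(\eta^k)$. The pair $(b^k,\psi)$ may be used in (5.9), and $\|b^k\|_{H^2}+[b^k,\psi]\le C$ by (5.7) and (5.8). Also,
$$\|\psi\circ Y^k-\psi\circ Y^{k-1}\|_{L^2(\Omega^0)}+\|b^k-b^{k-1}\|_2\le C\tau.$$
Thus $\mu^k=(U^{k+1},\psi\circ Y^k)+(v^{k+1},b^k)$ satisfies
$$|\mu^k-\mu^{k-1}|\le C\tau\big(1+F^k+\|\nabla u^{k+1}\|_{L^2(\Omega^k)}+[v^{k+1},u^{k+1}]\big).$$
By (5.7), $|\mu^k-\mu^l|\le C|t_k-t_l|^{1/2}$. By (5.8), $m_n(t)=\mu^k+o(1)$ for $t\in[t_k,t_{k+1})$, uniformly in $k$. This proves (5.3), so (5.4) holds.

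*Step 3: corrected test fields.* Fix an allowed test field $\varphi$ supported in $\{t<T\}$, with flux $c$ and $b=c/\gamma(\eta)$. We cannot pass to the limit with $c/\gamma(\eta_n)$, because the elastic term would be quadratic in $\nabla^2\eta_n$. We therefore change $\varphi$ slightly.

Cover $\operatorname{supp}c$ by finitely many sets $I_j\times V_j$. Here $I_j$ is a relatively open interval in $[0,T)$, and $V_j\subset M^\circ$ is the base of a box valid for $\eta(t)$ and $\eta_n(t)$, for $t\in I_j$ and large $n$. A partition of unity gives $c=\sum c_j$ with $|c_j|\le|c|$. Put $b_j=c_j/\gamma(\eta)$ and
$$Z=H^1(0,T;L^2)\cap C([0,T];W^{1,5}).$$
Reflect $b_j$ at $t=0$ and mollify at a scale that tends to zero sufficiently slowly. For large $n$ this gives functions $\hat b_{j,n}$, supported in a fixed compact subset of $I_j\times V_j$, with
$$\hat b_{j,n}\to b_j\ \text{ in }Z\cap L^2(0,T;H^2),\qquad \|\hat b_{j,n}\|_{C^3}\le\varepsilon^{-1/2}.$$

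The functions $z_{j,n}=\hat b_{j,n}\gamma(\eta_n)-c_j$ tend to zero in $Z$. The only term needing attention is
$$\hat b_{j,n}\,\partial_s\gamma(\eta_n)\,v_n-b_j\,\partial_s\gamma(\eta)\,v$$
in the time derivative. It tends to zero in $L^2$ by uniform convergence and (5.4).

Fix nonzero $\omega_j\in C_c^2(V_j)$ with $\omega_j\ge0$. For $t\in I_j$ define
$$\lambda_{j,n}=\frac{\int z_{j,n}\,dA}{\int\omega_j\gamma(\eta_n)\,dA},\qquad e_{j,n}=z_{j,n}-\lambda_{j,n}\omega_j\gamma(\eta_n),$$
and extend both by zero. The denominator is bounded below and uniformly Lipschitz in time. Hence $\lambda_{j,n}\to0$ in $H^1(0,T)$ and $e_{j,n}\to0$ in $Z$. Each $e_{j,n}(t)$ has mean zero. With $\mathcal F_j$ from (2.7), put
$$b_n=\sum_j(\hat b_{j,n}-\lambda_{j,n}\omega_j),\qquad \xi_n=\sum_j\mathcal F_je_{j,n},\qquad \varphi_n=\varphi+\xi_n.$$
Then $\xi_n$ is Lipschitz in space-time, $\xi_n\to0$ in $Z$, and $\|\xi_n(t)\|_{W^{1,\infty}}\le C/\varepsilon$. By (2.6) and (2.7),
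$$\varphi_n\circ\Phi_{\eta_n}=\frac{c+\sum_je_{j,n}}{\gamma(\eta_n)}\,\nu=b_n\nu.$$
So $(b_n,\varphi_n)(t_k)$ may be used in (5.9), and $[b_n(t_k),\varphi_n(t_k)]\le C\varepsilon^{1/2}$. With (5.7) we obtain
$$\sum_k\mathcal R^k\big(b_n(t_k),\varphi_n(t_k)\big)\to0. \tag{5.10}$$

*Step 4: passage to the limit.* After summation by parts, the fluid inertia in (5.10) is
$$-(U^0,\varphi_n(0))-\sum_k\big(U^{k+1},\ \varphi_n(t_{k+1})\circ Y^{k+1}-\varphi_n(t_k)\circ Y^k\big).$$
The first term tends to $-(u_0,\varphi(0))$. By Taylor's formula and (5.8), the contribution of $\varphi$ to the sum is
$$\int_0^T(u_n,\partial_t\varphi)+(u_n\otimes u_n,\nabla\varphi)\,dt+O(\varepsilon^{1/2}).$$
By (5.4) this converges to the same integral with $u$.

For $\xi_n$, integrate its derivative along $Y(t)=Y^k+(t-t_k)U^{k+1}$. On each time step the map $(t,y)\mapsto(t,Y(t,y))$ is bi-Lipschitz, with Jacobian close to one for $y\in\Omega^0$. So the contribution of $\xi_n$ is at most
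$$C\int_0^T\|u_n\|_2\|\partial_t\xi_n\|_2+\|u_n\|_{5/2}^2\|\nabla\xi_n\|_5\,dt.$$
This tends to zero by Lemma 2.5(c).

The shell inertia equals $-(v_0,b_n(0))-\int_0^T(v_n,\partial_tb_n)\,dt$. It converges because $b_n\to b$ in $Z$. The step functions with values $b_n(t_k)$ converge to $b$ in $L^2(H^2)$, since $\tau\varepsilon^{-1/2}\to0$ and $\lambda_{j,n}\to0$ uniformly. Those with values $\varphi_n(t_k)$ converge to $\varphi$ in $L^\infty(H^1)$. Hence the elastic, viscous and force terms converge, and (5.10) becomes (5.1). ∎

## 6 Convex shells and plates

The following proposition proves Theorem 5.2(i).

**Proposition 6.1.** *Suppose that $M$ lies on the boundary of the convex hull of $\Omega$. For every admissible $\eta$, the set $\Omega_\eta$ has density zero at $\mathcal H^2$-almost every contact point.*

*Proof.* Define the open set
$$E_\eta=\{(q,s):q\in M^\circ,\ s>\eta(q)\}\cup\big(\Gamma\times(0,\kappa)\big).$$
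The tangent planes along $M$ support $\Omega$, so $h_1,h_2\le0$ on $M$. Admissibility gives $\gamma>0$ on $E_\eta$. Thus $\Lambda$ is a local diffeomorphism there.

Let $n_\eta(x)$ count the preimages of $x$ in $E_\eta$. For $(q,s)\in E_0$, the point $q$ is the unique nearest point of $\overline\Omega$ to $\Lambda(q,s)$. Together with (2.2), this gives
$$\chi_\eta+n_\eta=1_\Omega+n_0\le1\quad\text{almost everywhere}.$$
Since $\Lambda$ is open on $E_\eta$, it is injective there, and its image misses $\Omega_\eta$.

Take a countable base of $\Sigma\setminus\partial M$ consisting of coordinate discs $V$ with closure in $M^\circ$ or in $\Gamma$. Put $A_V=\Lambda(E_\eta\cap(V\times\mathbb R))$. We claim that $A_V$ has density $\frac12$ at $\mathcal H^2$-almost every $x=\Phi_\eta(q)$, $q\in V$, having no other preimage in $\overline V$.

This is clear for $V\subset\Gamma$. For $V\subset M^\circ$, consider the closed set $L_V=\Lambda\{(q',s):q'\in\partial V,\ s\ge\eta(q')\}$. It does not contain $x$. Indeed, $s=\eta(q')$ is excluded by assumption. If $x=\Lambda(q',s)$ with $s>\eta(q')$, then $\Lambda(q,\eta(q)+\delta)$ would have a second preimage near $(q',s)$ for small $\delta>0$, contradicting injectivity.

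Outside $L_V$, Stokes' theorem gives, as in (2.3),
$$D1_{A_V}=\Phi_{\eta\#}(1_VN_\eta\,dA).$$
By (F1) and (F2), the two traces of $1_{A_V}$ differ at almost every $x$ under consideration. This proves the claim.

By (F1), almost every contact point has finitely many preimages, none of them in $\partial M$. Surround two of them by disjoint discs of the base whose closures contain no further preimages. The corresponding sets $A_V$ are disjoint, miss $\Omega_\eta$, and each have density $\frac12$. Hence $\Omega_\eta$ has density zero. ∎

The next proposition proves Theorem 5.2(ii). It combines a flux estimate of the type used in [GH, Liu] with a local form of the Lions–Villani inequality [LV].

**Proposition 6.2.** *Let $\Omega\subset\{x_3<0\}$ and $M\subset\{x_3=0\}$. For every global weak solution and every $t\ge0$, the set $S(\eta(t))\cap M$ has zero area.*

*Proof.* On $M$ we have $\nu=e_3$ and $\gamma=1$. For $q\in M^\circ$, let $d(q)$ be the least positive number with $q-d(q)e_3\in\Sigma$. This point belongs to $\Gamma$. By Sard's theorem, the vertical line is transversal to $\Sigma$ for almost every $q$. Thus, up to a null set, $M$ is covered by countably many discs $V$ such that $d\in C^4(\overline V)$ and a layer of fixed thickness below the graph of $-d$ lies outside $\Omega$.

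Fix such a disc. By (2.2) and admissibility, the gap $H=\eta+d$ is nonnegative, and the fluid above this layer is $\{-d<x_3<\eta\}$. A point of $V$ is singular exactly when $H=0$. In particular, $H(0,\cdot)>0$.

Let $u'=(u_1,u_2)$ and $Q=\int_{-d}^\eta u'\,dx_3$. In (2.5), take a function of $q$ and cut it off within the layer. For almost every $t$ this gives
$$\int_V\partial_tH\,\psi\,dA=\int_VQ\cdot\nabla\psi\,dA\qquad(\psi\in H_0^1(V)). \tag{6.1}$$
Where $H>0$, the upper trace of $u'$ vanishes. Therefore
$$|Q|^2\le H^3\int_{-d}^\eta|\partial_3u'|^2\,dx_3. \tag{6.2}$$

Let $0\le\omega\in C_c^\infty(V)$ and $H_\sigma=H+\sigma$ with $0<\sigma<1$. Integration by parts gives
$$X:=\int\frac{\omega^4|\nabla H|^4}{H_\sigma^2}=\int\frac{\operatorname{div}(\omega^4|\nabla H|^2\nabla H)}{H_\sigma}\le CX^{1/2}\|H\|_{H^2(V)}.$$
So $X$ is bounded on $[0,T]$, independently of $\sigma$. Taking $\psi=\omega/H_\sigma$ in (6.1) and using (6.2), we get
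$$\Big|\frac d{dt}\int\omega\log H_\sigma\,dA\Big|\le C\|\nabla u\|_2\,(1+X^{1/4}).$$
Integrate in time and let $\sigma\downarrow0$. Then $\int\omega\log H(t)\,dA>-\infty$ for every $t$. Hence $H(t)>0$ almost everywhere in $V$. ∎

## 7 Outlook

We have not decided whether contact actually occurs in finite time, and we make no claim of uniqueness. Definition 5.1 leaves the reaction at contact and focal points undetermined. For nonconvex shells it also remains open whether (5.1) holds in exceptional components. There, the flux through a self-contact set of positive area could oscillate in time without being seen by the test fields. A unilateral contact law for the outer side of the shell might remove this last restriction.

## Appendix

### A.1 Further facts used

**(F1) Area formula** [MM]. Let $\Phi\in W^{1,p}(\Sigma;\mathbb R^3)$, $p>2$, be continuous, with Jacobian $|N|$. Then $\Phi(\Sigma)$ is countably $\mathcal H^2$-rectifiable, and for every Borel function $\psi\ge0$,
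$$\int_\Sigma\psi|N|\,dA=\int\sum_{\Phi(q)=x}\psi(q)\,d\mathcal H^2(x).$$

**(F2) Traces in $BV$** [AFP, Proposition 4.4 and Theorem 3.77]. Let $S\subset\mathbb R^3$ be compact and countably $\mathcal H^2$-rectifiable, with finite measure and orientation $\mathbf n$. Every bounded function in $W^{1,1}(\mathbb R^3\setminus S)$ belongs to $BV(\mathbb R^3)$. A function $F$ of class $BV_{\rm loc}$ on an open set has one-sided traces $F^\pm$ at $\mathcal H^2$-almost every point of $S$ in that set. They are limits in mean over half-balls, and the restriction of $DF$ to $S$ is $(F^+-F^-)\otimes\mathbf n\,\mathcal H^2$.

**(F3) The divergence equation.** Let $O\subset\mathbb R^m$ be open and connected, and let $A\subset O$ be compact. On functions of mean zero supported in $A$ there is a linear operator $\mathcal B$ with $\operatorname{div}\mathcal Be=e$, whose values are supported in a fixed compact subset of $O$. It is bounded in $L^p$ and in $W^{1,p}$ for $1\le p\le\infty$, and in $C^2$.

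No gain of derivatives is asserted, and the construction is elementary. On a cube, fix a smooth bump $\rho$ of integral one and put $\bar e(y')=\int e\,dy_1$. The function $e-\rho(y_1)\bar e(y')$ has a compactly supported primitive in $y_1$, and $\bar e$ is treated by induction on $m$. For general $O$, use a partition of unity and move the means along chains of overlapping cubes.

### A.2 Deferred proof

*Proof of Theorem 5.2(iii).* Let $|\eta|<\alpha<\kappa$ on $[0,T]\times M$. There are no singular points and no exceptional components during this time. Integration by parts [L, Proposition 2.5] gives
$$-(u\otimes u,\nabla\varphi)=((u\cdot\nabla)u,\varphi)-\int_M(\partial_t\eta)^2\,b\,\gamma(\eta)\,dA.$$
This turns (5.1) into the identity of [L, Definition 5.1]. It remains to enlarge the class of test fields.

The test pairs $(b,\varphi)$ of [L] vanish at $T$. Their first component lies in $W=H^1(0,T;L^2)\cap L^2(0,T;H_0^2)$, and $c=b\gamma(\eta)$ has mean zero. The field $\varphi$ is the sum of two terms. One is a solenoidal field equal to $c\nu/\gamma$ for $|s|<\alpha$. The other is a limit, in space-time $H^1$ and in $L^\infty(L^4)$, of solenoidal fields vanishing at $T$ and near the lateral boundary.

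Multiplication by $\gamma(\eta)^{\pm1}$ is bounded on $W$, and $W\subset C([0,T];H^1)$. Approximate $c$ in $W$ by functions $c_m\in C_c^2([0,T)\times M^\circ)$ of mean zero. Apply (2.9) with one fixed cutoff, supported in $(-\kappa,\kappa)$ and equal to one near $[-\alpha,\alpha]$, and with $\mathcal B$ taken in $\{x\in\Omega:\operatorname{dist}(x,\Sigma)>\alpha\}$. This defines a time-independent linear map $\mathcal G$, bounded in $L^2$ and in $H^1$. The fields $\mathcal Gc_m$ are test fields and converge to $\mathcal Gc$ in $H^1(L^2)\cap C(H^1)$. Hence the identity holds for $(b,\mathcal Gc)$.

The remainder $\varphi-\mathcal Gc$ is again a limit of solenoidal fields vanishing at $T$ and near the lateral boundary. A small time shift and mollification turn these into test fields with zero flux, converging in $H^1$ and weakly-* in $L^\infty(L^4)$. Since $(u\cdot\nabla)u\in L^1(L^{4/3})$ by [L, Korollar 2.4], every term passes to the limit. ∎

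## References

[AFP] L. Ambrosio, N. Fusco, D. Pallara, *Functions of Bounded Variation and Free Discontinuity Problems*, Oxford University Press, 2000.

[BKS] B. Benešová, M. Kampschulte, S. Schwarzacher, A variational approach to hyperbolic evolutions and fluid-structure interactions, arXiv:2008.04796.

[BKLM1] M. Bukal, I. Kukavica, L. Li, B. Muha, A no-contact result for a plate-fluid interaction system in dimension three, arXiv:2510.09992.

[BKLM2] M. Bukal, I. Kukavica, L. Li, B. Muha, A global existence result on weak solutions for the 3D Navier-Stokes-plate system with no contact, arXiv:2511.22754.

[CGH] J.-J. Casanova, C. Grandmont, M. Hillairet, On an existence theory for a fluid-beam problem encompassing possible contacts, *J. Éc. polytech. Math.* 8 (2021), 933–971.

[CDEG] A. Chambolle, B. Desjardins, M. J. Esteban, C. Grandmont, Existence of weak solutions for the unsteady interaction of a viscous fluid with an elastic plate, *J. Math. Fluid Mech.* 7 (2005), 368–404.

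[F] E. Feireisl, On the motion of rigid bodies in a viscous incompressible fluid, *J. Evol. Equ.* 3 (2003), 419–441.

[G] C. Grandmont, Existence of weak solutions for the unsteady interaction of a viscous fluid with an elastic plate, *SIAM J. Math. Anal.* 40 (2008), 716–737.

[GH] C. Grandmont, M. Hillairet, Existence of global strong solutions to a beam-fluid interaction system, *Arch. Ration. Mech. Anal.* 220 (2016), 1283–1333.

[KMT] M. Kampschulte, B. Muha, S. Trifunović, Global weak solutions to a 3D/3D fluid-structure interaction problem including possible contacts, arXiv:2304.11809.

[L] D. Lengeler, *Globale Existenz für die Interaktion eines Navier-Stokes-Fluids mit einer linear elastischen Schale*, Dissertation, Universität Freiburg, 2011.

[LR] D. Lengeler, M. Růžička, Weak solutions for an incompressible Newtonian fluid interacting with a Koiter type shell, *Arch. Ration. Mech. Anal.* 211 (2014), 205–255.

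[LV] P.-L. Lions, C. Villani, Régularité optimale de racines carrées, *C. R. Acad. Sci. Paris Sér. I* 321 (1995), 1537–1541.

[Liu] Y. Liu, Global strong solutions without contact for a viscous fluid interacting with a purely elastic beam, arXiv:2610.22090.

[MM] M. Marcus, V. J. Mizel, Transformations by functions in Sobolev spaces and lower semicontinuity for parametric variational problems, *Bull. Amer. Math. Soc.* 79 (1973), 790–795.

[MR] C. Mîndrilă, A. Roy, Existence of weak solutions for incompressible fluid-Koiter shell interactions with Navier slip boundary condition, arXiv:2602.20016.

[MS] B. Muha, S. Schwarzacher, Existence and regularity of weak solutions for a fluid interacting with a non-linear shell in three dimensions, arXiv:1906.01962.

[SST] J. A. San Martín, V. Starovoitov, M. Tucsnak, Global weak solutions for the two-dimensional motion of several rigid bodies in an incompressible viscous fluid, *Arch. Ration. Mech. Anal.* 161 (2002), 113–147.

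[T] S. Trifunović, Contact in fluid-plate interaction: formation and detachment, arXiv:2505.10508.
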